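\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\tG}{\tilde G}
\newcommand{\tH}{\tilde H}
\newcommand{\tP}{\tilde P}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\z}{\mathfrak z}
\newcommand{\m}{\mathsf m}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\Ga}{\Gamma_{\mathrm{ell}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

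\begin{document}
\title{The local twisted Gan--Gross--Prasad conjecture over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the local twisted Gan--Gross--Prasad conjecture for $U(V_K)/U(V)$ and $GL(V)/U(V)$ over every $p$-adic field, including $p=2$. The multiplicity is at most one for all irreducible representations, and the conjectured root number formulas hold for all generic $L$-parameters.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{GGP23}, Gan, Gross and Prasad introduced a Galois twist of the Fourier--Jacobi branching problem of \cite{GGP12}. Let $F$ be a finite extension of $\mathbb Q_p$, let $E$ and $K$ be quadratic field extensions of $F$, and put $L=E\otimes_FK$. There are two skew-hermitian spaces $V$ of dimension $n$ over $E$. They become isometric over $K$, so both groups $H_V=U(V)$ lie in $G=U(V_K)$. If $K=E$, then $G=GL(V)$. Fix a nontrivial character $\psi$ of $F$ and a unitary character $\mu$ of $E^\times$ extending $\omega_{E/F}$. They determine a Weil representation $\omega_V$ of $H_V$, and we put
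\[
m_V(\pi)=\dim\Hom_{H_V}(\pi,\omega_V).
\]
Fix $e\in E^\times$ of trace zero, and let $\psi_E=\psi\circ\tr_{E/F}$ and $\psi_{E,e}=\psi_E(e\,\cdot)$.

\begin{conjecture}[{\cite[Conjectures 2.1 and 8.3]{GGP23}}]\label{conj}\leavevmode
\begin{enumerate}
\item $m_V(\pi)\le1$ for every irreducible representation $\pi$ of $G$.
\item For every generic $L$-parameter $M$ of $G$, $\sum_V\sum_{\pi\in\Pi_M}m_V(\pi)=1$.
\item The space $V$ that contributes to this sum satisfies
\[
\mu(\det V)=\epsilon(\tfrac12,\As(M)\mu^{-1},\psi_E)\,\det(\As(M))(e)\,\omega_{K/F}(e^2)^{n(n-1)/2}.
\]
\item The representation that contributes has the following character of $A_M=\prod_i(\mathbb Z/2\mathbb Z)a_i$:
\[
\chi(a_i)=\epsilon(\tfrac12,[\As(M_i)+\As(M)+\As(M/M_i)]\mu^{-1},\psi_{E,e}).
\]
\end{enumerate}
\end{conjecture}

Here $\As$ is the Asai representation for $L/E$, and packets are labelled by the Whittaker datum attached to $\psi\circ\tr_{K/F}$. If $K=E$, then $\As(M)$ is the tensor product of $M$ with its conjugate dual, and (4) is empty.

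The case $n\le2$ and the case of irreducible unitary principal series are treated in \cite{GGP23}. For $K\ne E$, Chen and Gan \cite{CG} proved the conjecture when $M$ is a sum of conjugate self-dual characters of parity $(-1)^{n-1}$. Le proved (2)--(4) for tempered $M$ and odd $p$, in \cite{Le1} for $K=E$ and in \cite{Le2} for $K\ne E$. When $E$ or $K$ is split, the analogue of (1) is due to Sun \cite{Sun} and to Chen, Sun and Weng \cite{CSW}.

\subsection{Main results}
\begin{theorem}\label{main}
Conjecture \ref{conj} holds for every $p$, whether or not $K=E$.
\end{theorem}

This goes beyond \cite{Le1,Le2} in three ways: it includes (1) for all irreducible representations, it allows non-tempered parameters, and it allows $p=2$. As in those papers, we use the local Langlands correspondence and its character identities \cite{Mok}. We do not use the main theorems of \cite{Le1,Le2}.

\subsection{Multiplicity one and standard modules}
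We prove (1) in a stronger form.

\begin{theorem}\label{one}
For every irreducible representation $\pi$ of $G$, $\sum_Vm_V(\pi)\le1$.
\end{theorem}

The proof uses the vector-valued form of the Gelfand--Kazhdan argument, for which see \cite{CSW}. At a semisimple double coset the stabilizer acts through two Weil representations. If they agree, the distribution theorem of \cite{AGRS,Sun} applies. If they differ, a parity argument excludes distributions on the nilpotent cone.

Next we show that the multiplicity of a standard module does not depend on its exponents (Theorem \ref{standard}). This extends the Mackey theory of \cite{GGP23} and plays the role that \cite{MW12} plays for Bessel models. It reduces (2)--(4) to tempered parameters. For odd $p$, one could stop there and quote \cite{Le1,Le2}.

\subsection{Geometric formulas}
To reach $p=2$, we give a proof of the tempered case that works for all $p$. It rests on the following formula and its twisted variant. The Weil index $\gamma$ and the elliptic measure are defined below.

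\begin{theorem}\label{introgeom}
For every tempered representation $\pi$ of $G$,
\[
\sum_V\mu(\det V)m_V(\pi)=\lim_{z\to0^+}\gamma^{-n}\sum_V\int_{\Ga(H_V)}\Theta_\pi(h)\frac{\bar\mu(\det(h-1))}{|\det(h-1)|_E^{1/2-z}}\,dh .
\]
\end{theorem}

The method is that of Waldspurger and Beuzart-Plessis \cite{Wa10,BP15,BP20}. The two trace formulas, the shape of their geometric sides for odd $p$, the endoscopic comparison, and the idea of fixing a constant by \cite{CG} are due to Le. His restriction on $p$ comes from a theorem of Konno on twisted characters. We instead show that the twisted and untwisted traces of the Weil representation have the same explicit local form (Lemma \ref{local}). By Theorem \ref{one}, only the signed sum over $V$ is needed, and this lets us treat both trace formulas at once.

\subsection{Organization of the paper}
Sections \ref{prelim} and \ref{weil} contain the preliminaries. Theorem \ref{one} is proved in Section \ref{GK}, and standard modules are treated in Section \ref{mackey}. Sections \ref{spec} and \ref{geom} give the spectral and geometric expansions. Section \ref{endo} completes the proofs of Theorems \ref{introgeom} and \ref{main}.

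\section{Preliminaries}\label{prelim}

\subsection{Groups, measures and notations}
Let $\sigma$ and $\tau$ be the involutions of $L$ coming from $E/F$ and $K/F$. We identify algebraic groups with their $F$-points. We write $\cS(Z)$ for the locally constant compactly supported functions on $Z$, $\Xi$ for the Harish-Chandra function of $G$, $\varsigma\ge1$ for a log-norm, $\mathcal C(G)$ for the Harish-Chandra--Schwartz space, and $D^G$ for the Weyl discriminant. Parabolic induction and Jacquet modules are normalized.

We consider two cases, each said to have rank $n$.
\begin{itemize}
\item[(U)] $W=V$ and $\tH=H=U(V)$.
\item[(T)] $W=X\oplus X^*$ is a polarized skew-hermitian space of dimension $2n$, $H=GL(X)$, and $\tH\subset U(W)$ consists of the elements exchanging $X$ and $X^*$. Thus $\tH$ is the twisted space of nondegenerate sesquilinear forms on $X^*$.
\end{itemize}
In both cases $G=H(K)$, $\tG=\tH(K)$, and $\omega$ is the Weil representation of $U(W)$. By a representation $\tilde\pi$ of $\tG$ we mean one of the group $G\cup\tG$. Its restriction to $G$ is $\pi$, and its character on $\tG$ is $\Theta_{\tilde\pi}$. Centralizers $G_x$, $H_y$ of semisimple elements are products of unitary and general linear groups.

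The maximal split torus centralizing $\tG$ is trivial if $K\ne E$, and is $F^\times$ if $K=E$. In the latter case, in Sections \ref{spec}--\ref{endo} we divide $G$ and $\tG$ by the subgroup generated by a uniformizer, without changing notation. This is harmless, since it can be achieved by unramified twists that are trivial on $H$.

Let $\Ga(\tH)$ be the set of regular classes $y\in\tH$ with $H_y$ compact. Its measure is locally $D^{\tH}(y)\,dt$, where $t\mapsto yt$ is the chart given by $H_y$ and $dt$ has total mass one. The same notation is used on Lie algebras.

\subsection{Quasi-characters and strongly cuspidal functions}
A quasi-character is an invariant function $\theta$ that has an expansion $\theta(xe^Y)=\sum_\cO c_{\theta,\cO}(x)\hat j(\cO,Y)$ near each semisimple $x$. Here $\cO$ runs over the nilpotent orbits of $\g_x$, and $\hat j(\cO,\cdot)$ is the Fourier transform of the orbital integral. Characters are quasi-characters, $(D^{\tG})^{1/2}\theta$ is locally bounded, and $\hat j(\cO,t^{-1}Y)=|t|^{\dim\cO/2}\hat j(\cO,Y)$ for $t\in F^{\times2}$.

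A function $f\in\cS(\tG)$ is strongly cuspidal if $\int_Uf(uy)\,du=0$ for every proper twisted parabolic $\tP$, with unipotent radical $U$, and every $y\in\tP$. The definition on Lie algebras is similar. Put $f^g(y)=f(g^{-1}yg)$. Let $\cQ$ be the span of the tempered characters of $\tG$ and of the wave packets $\int a(\lambda)\Theta_{\Ind_{\tP}\tilde\pi_\lambda}\,d\lambda$. Here $\tP$ is proper, $\tilde\pi$ is tempered, $\lambda$ runs over the unitary unramified twists, and $a$ is continuous. The following results hold for all $p$.
\begin{itemize}
\item[(Q1)] If $f$ is strongly cuspidal and $\varphi$ is a test function, then $g\mapsto\int f^g\varphi$ has compact support modulo the split centre. The distribution $\theta_f=\int_Gf^g\,dg$ is a quasi-character. On a reductive Lie algebra, every quasi-character of compact support modulo conjugation is some $\theta_f$. See \cite[\S\S5--6]{Wa10}, \cite[\S\S5.5--5.6]{BP20} and \cite[\S2.13]{BW}.
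\item[(Q2)] For strongly cuspidal $f\in\cS(\tG)$ we have $\theta_f\in\cQ$ \cite[Proposition 2.10]{BW}. An element of $\cQ$ that vanishes on the regular elliptic set is a linear combination of properly induced tempered characters and wave packets. This follows from the orthogonality relations for elliptic characters \cite{Ar93,MW18}.
\item[(Q3)] If $G_0=H_0(K)$ with $H_0$ connected reductive, then $G_0=\bigcup_iH_0A_iC$. Here $C$ is compact, and the $A_i$ are finitely many split tori on which $\tau$ acts by inversion \cite{BO}.
\end{itemize}

\subsection{The local Langlands correspondence}
The packet $\Pi_M$ consists of representations $\pi(M,\eta)$, where $\eta$ runs over the characters of $A_M$ trivial on $-1$. Let $M$ be tempered, and let $s$ be an involution in its centralizer, with eigenspaces $M_\pm$ of dimensions $n_\pm$. Put $\theta_{M,s}=\sum_\eta\eta(s)\Theta_{\pi(M,\eta)}$ and $\theta_M=\theta_{M,1}$. If $K=E$, we take only $s=1$.

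Regular semisimple classes in the groups $H_V$, for both $V$ together, are parametrized by triples $(C,y,c)$. Here $C=C_0\otimes E$, where $C_0=\prod_{i\in I}F_i$ is an \'etale $F$-algebra of degree $n$; the element $y\in C$ is a generator of norm one; and $c\in C_0^\times/N(C^\times)$. The stable class is $\xi=(C,y)$. In case (T), the classes $b\in\tH$ with $b^2|_X$ of type $\xi$ form a torsor under the same group $C_0^\times/N(C^\times)$. The same holds over $K$ \cite{WaF}. We use four facts.
\begin{itemize}
\item[(L1)] If $M$ is generic, the standard modules of the members of $\Pi_M$ are irreducible \cite[Proposition 9.1]{GI}.
\item[(L2)] Let $\Pi$ be the base change of a tempered $M$ to $GL_n(L)$. Fix $\vartheta\in\tH$ inducing $g\mapsto J_n{}^t\sigma(g)^{-1}J_n^{-1}$, where $J_n$ is antidiagonal with alternating signs. Extend $\Pi$ to $\tilde\Pi$ by the Whittaker normalization at $\vartheta$, rescaled by a constant depending only on $n$ and $\det M$. Then $\Theta_{\tilde\Pi}(b)=c\,\theta_M(\xi)$ when $b^2$ has type $\xi$, where $c\neq0$ depends only on $n$ and $\det M$. This is \cite[Theorem 3.2.1]{Mok}; for $K=E$ it is elementary.
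\item[(L3)] Let $K\ne E$ and $n_\pm>0$. Fix characters $\mu_\pm$ of $L^\times$ extending $\omega_{L/K}^{n_\mp}$, and put $M'_\pm=M_\pm\mu_\pm^{-1}$. For a regular class $x=(C,y,c)$ of $G$, the value $D^G(x)^{1/2}\theta_{M,s}(x)$ is
\[
\kappa_0\sum_{I=I_+\sqcup I_-}\ \prod_{i\in I_-}\sgn_i(c_ir_x(y_i))\prod_\pm\mu_\pm(\det(1+y_\pm))\,D(y_\pm)^{1/2}\theta_{M'_\pm}(y_\pm).
\]
The sum is over partitions of degrees $n_\pm$, and $\sgn_i$ is the norm residue character of the $i$-th factor. The constant $\kappa_0$ is independent of $M$. The rational function $r_x$ depends only on the characteristic polynomial of $x$, and is defined over $E$ if that polynomial is. See \cite[Theorem 3.2.1]{Mok} and \cite[\S1.10]{WaF}.
\item[(L4)] For regular $\cO$, the coefficient $c_{\Theta_\pi,\cO}(1)$ is the dimension of the corresponding space of Whittaker functionals \cite{MW87,Va}. If $n$ is odd or $K=E$, then $\g$ has one regular nilpotent orbit. Otherwise it has two, $\cO_1$ and $\cO_2$, and the coefficients of $\theta_{M,s}$ are $1$ and $(-1)^{n_-}$. Indeed, a tempered packet has one generic member for each Whittaker datum, and their characters are $1$ and $s\mapsto(-1)^{n_-}$ \cite{At,GGP12}.
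\end{itemize}

\section{Weil representations}\label{weil}

\subsection{An explicit formula}
Let $W$ be skew-hermitian of dimension $m$. Put $[v,w]=\tr_{E/F}\la v,w\ra$ and use the self-dual measure. Let $\rho$ be the Heisenberg representation, with $\rho(v)\rho(w)=\psi(\frac12[v,w])\rho(v+w)$. Other normalizations amount to rescaling $\psi$ and do not affect our arguments. The map $\phi\mapsto\rho(\phi)$ identifies $\cS(W)$ with the space $\omega\otimes\bar\omega$ of finite rank operators, and $\tr\rho(\phi)=\phi(0)$.

Let $\gamma$ be the Weil index of $\psi\circ N_{E/F}$. For invertible $Y\in\mathfrak u(W)$ we have the principal value
\begin{equation}\label{gauss}
\int_W\psi(\la Yv,v\ra)\,dv=\gamma^m\mu(\det W\det Y)\,|\det Y|_E^{-1/2}.
\end{equation}
If $g\in U(W)$ and $g-1$ is invertible, then
\begin{equation}\label{symbol}
\begin{gathered}
\omega(g)=\Theta_W(g)\int_W\psi\Big(\tfrac12\Big\la\tfrac{g+1}{g-1}v,v\Big\ra\Big)\rho(v)\,dv,\\
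\Theta_W(g)=\gamma^m\mu(\det W)\,\mu(\det(g-1))\,|\det(g-1)|_E^{-1/2}.
\end{gathered}
\end{equation}
This is the well-known Weyl symbol formula, and we recall the reason. The integral intertwines $\rho(v)$ with $\rho(gv)$. The product of the integrals for $g_1$ and $g_2$ is the one for $g_1g_2$, multiplied by \eqref{gauss} at $Y=(g_1-1)^{-1}(g_1g_2-1)(g_2-1)^{-1}$. Since $\gamma^m\mu(\det W)=\pm1$, the formula is multiplicative and defines a splitting of the metaplectic cover. These splittings are compatible with orthogonal sums. For $W=X\oplus X^*$, comparing traces shows that $GL(X)$ acts on $\cS(X^*)$ by the geometric action twisted by $\mu|\det|_E^{1/2}$. These two properties characterize Kudla's splittings \cite{Ku}.

We use the following properties. The first two follow from \eqref{symbol}.
\begin{itemize}
\item[(W1)] Let $W=\bigoplus\mathrm{Res}\,W_i$, with $W_i$ skew-hermitian relative to $(F_i\otimes E)/F_i$. Then $\omega$ restricts to $\prod U(W_i)$ as $\bigotimes\omega_{W_i}$, formed with $\psi\circ\tr$ and $\mu\circ N$.
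\item[(W2)] Let $\delta$ be a $\sigma$-linear involution of $W$ with $\la\delta v,\delta w\ra=\la w,v\ra$. The anti-automorphism $\rho(v)\mapsto\rho(-\delta v)$ sends $\omega(g)$ to $\omega(\delta g^{-1}\delta^{-1})$.
\item[(W3)] For isotropic $R\subset W$, the mixed model is $\cS(R^*)\otimes\omega_{R^\perp/R}$. Let $\z_R$ consist of the $Y\in\mathfrak u(W)$ with $YW\subset R$. For $Y\in\z_R$, the element $1+Y$ acts by multiplication by $\psi(\la Yx,x\ra)$, $x\in R^*$. Evaluation at $0$ maps $\omega$ onto $\mu|\det|_E^{1/2}\boxtimes\omega_{R^\perp/R}$, equivariantly for the stabilizer of $R$.
\item[(W4)] For $m=1$, each character of $U(1)$ occurs exactly once in the sum of the two Weil representations \cite[Theorem 3.1]{GGP23}. Hence $\omega$ is admissible, and remains so on a product as in (W1) if each $F_i\otimes E$ is a field.
\end{itemize}

\subsection{A local character expansion}
Let $\varphi\in\cS(\tH)$. In case (U), $\omega(\varphi)$ has finite rank. In case (T), the operator $\omega(b)$, $b\in\tH$, has a kernel $\kappa(b)\psi([bx',x])$ on $X^*\times X^*$, with $\kappa$ locally constant. We then define $\tr\omega(\varphi)$ as the integral of the kernel of $\omega(\varphi)$ over the diagonal. The integrand has compact support, since it is the Fourier transform of a test function on the space of sesquilinear forms, evaluated at $x\otimes\bar x$.

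Let $y\in\tH$ be semisimple, and suppose that $H_y$ has compact centre. Write $W=W_1\perp W'$ with $W_1=\ker(y-1)$. Then $H_y=U(W_1)\times H'$. For $\alpha\in\cS(\h_y)$, put
\[
\Phi_y(\alpha)=\int_{W_1}\int_{\h_y}\alpha(Y)\psi(\la Yv,v\ra)\,dY\,dv .
\]
The function of $v$ has compact support, because the moment map of $U(W_1)$ is proper.

\begin{lemma}\label{local}
Let $\cU$ be a small invariant neighborhood of $0$ in $\h_y$. If $\varphi$ is supported on the conjugates of $y\exp\cU$, then
\[
\tr\omega(\varphi)=D^{\tH}(y)\,\Theta_{W'}(y)\int_{H_y\backslash H}\Phi_y\big(Y\mapsto1_\cU(Y)\varphi^h(ye^Y)\big)\,dh .
\]
\end{lemma}

\begin{proof}
By descent, we must identify the invariant distribution induced on $\cU$, and it suffices to do so near $0$. For a small lattice $\Gamma\subset W$, let $e_\Gamma$ be the average of $\rho$ over $\Gamma$. By \eqref{symbol}, if $g-1$ is invertible, then $\tr(\omega(g')e_\Gamma)=\Theta_W(g)$ for all $g'$ near $g$ and all small $\Gamma$.

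For small $Y$ put $Y'=2\tanh(Y/2)$. Applying Fourier transform to the Gaussian in \eqref{symbol}, and using \eqref{gauss}, gives
\[
\tr(\omega(e^Y)e_\Gamma)=\int_{\Gamma^\perp}\psi(\la Y'v,v\ra)\,dv=\int_{\Gamma^\perp}\psi(\la Yv,v\ra)\,dv .
\]
Here $\Gamma$ runs over the small multiples of a fixed lattice. The second equality holds because $Y'=Yr^2$ with $r$ self-adjoint and close to $1$.

In case (U), the restriction of $\omega=\omega_{W_1}\otimes\omega_{W'}$ to $H_y$ is admissible. So traces can be computed by inserting $e_{\Gamma_1}\otimes e_{\Gamma'}$ and shrinking the lattices. The two formulas above give the lemma.

In case (T), write $X^*=X_1^*\oplus X'^*$, where $X_1^*$ is the kernel of $y^2-1$. The quadratic form $[ye^Yx,x]$ is an orthogonal sum for this decomposition. It is nondegenerate on $X'^*$, so the integral over $X'^*$ stabilizes on large lattices and is constant for small $Y$. On $X_1^*$ it equals $\la\sinh(Y)v,v\ra$, where $v=x+yx\in W_1$. We may replace $\sinh Y$ by $Y$ as before. Thus the distribution is a constant multiple of $\Phi_y$. When $b-1$ is invertible, inserting $e_\Gamma$ shows that the diagonal integral for $\omega(b)$ equals $\Theta_W(b)$. Since $\Theta_W(ye^Y)=\Theta_{W'}(y)\Theta_{W_1}(e^Y)$ for small generic $Y$, the constant is $\Theta_{W'}(y)$.
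\end{proof}

\section{Multiplicity at most one}\label{GK}

In this section we also allow $E$ or $K$ to be split. We then let $m_V(\pi)$ be the dimension of the space of invariant forms on $\pi\otimes\bar\omega_V$. By (W4), this agrees with the earlier definition when $E$ is a field.

Let $V$ and $V'$ be either equal or non-isometric, with unitary groups $H$ and $H'$. The group $H\times H'$ acts on the set $\mathcal X$ of isometries $V'_K\to V_K$, and on $\Omega=\omega_V\otimes\bar\omega_{V'}$. If $V\ne V'$, put $\cH=H\times H'$ and $\chi=1$. If $V=V'$, choose $\delta$ as in (W2). Let $\iota$ act on $\mathcal X=G$ by $g\mapsto\delta g^{-1}\delta^{-1}$, and on $\Omega=\cS(V)$ through $v\mapsto-\delta v$. By (W2) this gives actions of $\cH=(H\times H)\rtimes\la\iota\ra$, and we let $\chi$ be the sign character of $\cH$. For a subgroup $\cH_1\subset\cH$ acting on a space $Z$, put
\[
\mathcal D(Z,\cH_1)=\Hom_{\cH_1}(\cS(Z)\otimes\Omega,\chi).
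\]

\begin{theorem}\label{dist}
$\mathcal D(\mathcal X,\cH)=0$.
\end{theorem}

\subsection{The nilpotent cone}
\begin{lemma}\label{aniso}
Let $a\in F^\times$ be a non-norm from $E$, and let $T$ be a $U(V)$-invariant linear form on $\cS(\mathfrak{su}(V))\otimes\omega_V\otimes\bar\omega_{aV}$. If $T$ and its Fourier transform along $\mathfrak{su}(V)$ are supported on the nilpotent cone, then $T=0$.
\end{lemma}

\begin{proof}
Suppose that $\dim V$ is even. Fix a vector in $\omega_V\otimes\bar\omega_{aV}$. We obtain a distribution on the odd-dimensional quadratic space $\mathfrak{su}(V)$ which, together with its Fourier transform, is supported on the null cone. In the Weil representation of $Mp_2(F)$ attached to this space, it is therefore fixed by the upper and lower unipotent subgroups. These generate $Mp_2(F)$, and the representation is genuine. So the distribution is zero.

Suppose that $\dim V$ is odd. There are finitely many nilpotent orbits, and their stabilizers are unimodular. It suffices to show that $\omega_V\otimes\bar\omega_{aV}$ has no coinvariants under the centralizer of a nilpotent element $N$. The space $V$ is an orthogonal sum of Jordan blocks of $N$, one of which has odd size $d$. By (W1), we may assume that $V$ is this block.

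Let $d\ge3$. The centralizer contains $1+teN^{d-1}$ for $t\in F$, and $R=N^{d-1}V$ is an isotropic line. In the mixed model these elements act through the anisotropic form $N_{E/F}(x)-aN_{E/F}(x')$. So their coinvariants are given by evaluation at $0$. We obtain the same representation for $R^\perp/R$, which is a block of size $d-2$, and the centralizer maps onto the centralizer for that block. This reduces us to $d=1$, where (W4) applies.
\end{proof}

\subsection{Proof of Theorem \ref{dist}}
The orbit of $g\in\mathcal X$ is closed exactly when $x=g\tau(g)^{-1}$ is semisimple. The stabilizer in $H\times H'$ is then $H_x$, embedded by $h\mapsto(h,g^{-1}hg)$. The normal space is $N_g=k\h_x\simeq\h_x$, where $k\in K^\times$ has trace zero, and $Y\mapsto e^Yg$ is a slice. By the slice theorem and Frobenius reciprocity \cite[\S\S2.3, 3.1]{AG}, it suffices to prove that $\mathcal D(N_g,\cH_g)=0$ for all such $g$. We use induction on $\dim H_x$.

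Let $C=L[x]^\tau$. This is an \'etale $E$-algebra stable under the adjoint involution, so $C=C_0\otimes E$ with $C_0=\prod F_i$. Correspondingly $V=\bigoplus\mathrm{Res}\,V_i$ and $H_x=\prod U(V_i)$. Put $B=\mathrm{End}_C(V)$. The map $b\mapsto g^{-1}bg$ makes $V'$ a $B$-module. It becomes isomorphic to $V$ over $K$, so there is a $B$-isomorphism $u:V'\to V$. The two forms induce the same involution on $B$. Hence $u$ is an isometry onto $\bigoplus\mathrm{Res}(a_iV_i)$ for some $a_i\in F_i^\times$. By (W1),
\[
\Omega|_{H_x}=\bigotimes_i\omega_{V_i}\otimes\bar\omega_{a_iV_i}.
\]

Suppose first that every $a_i$ is a norm from $F_i\otimes E$. We may then take $u$ to be an isometry onto $V$, so $V=V'$. Replacing $g$ by $gu^{-1}$, we may assume $g\in C\otimes K$. Choose $\delta_1$ as in (W2), inducing the adjoint involution on $C$, and write $\delta_1=h\delta$ with $h\in H$. Then $(h,h)\iota$ fixes $g$. It acts on $N_g\times V$ by
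\[
(Y,v)\mapsto(-\delta_1Y\delta_1^{-1},-\delta_1v).
\]
Every $H_x$-invariant distribution on $\h_x\times V$ is invariant under this map, by \cite{AGRS} in the form of \cite[Theorem D$''$]{Sun}. So $\mathcal D(N_g,\cH_g)=0$.

Suppose now that some $a_i$ is not a norm. Let $Y\in N_g$ be semisimple and noncentral. If $Y$ is small, its stabilizer and normal space in $N_g$ are those of $e^Yg$ in $\mathcal X$. By induction, every element of $\mathcal D(N_g,\cH_g)$ vanishes near the orbit of $Y$. Since dilations preserve $\mathcal D(N_g,\cH_g)$, this holds without the smallness assumption. So all its elements are supported where the semisimple part is central. The Fourier transform along $[\h_x,\h_x]$, for the trace form, also preserves $\mathcal D(N_g,\cH_g)$. Transforms in the other factors do not change the support in $\mathfrak{su}(V_i)$. After fixing test vectors in all other variables, Lemma \ref{aniso} applies to $V_i$ and gives $\mathcal D(N_g,\cH_g)=0$. \qed

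\subsection{Proof of Theorem \ref{one}}
Conjugation by $\delta$ takes $\pi$ to $\pi^\vee$ \cite[Chapter 4]{MVW}, and takes $\bar\omega_V$ to $\omega_V$. So $m_V(\pi)$ is also the dimension of the space of invariant forms on $\pi^\vee\otimes\omega_V$. Let $\lambda_1$ be a nonzero such form, and let $\lambda_2$ be a nonzero $H'$-invariant form on $\pi\otimes\bar\omega_{V'}$. They give equivariant surjections
\[
\alpha_1:\cS(G)\otimes\omega_V\to\pi,\qquad\alpha_2:\cS(G)\otimes\bar\omega_{V'}\to\pi^\vee .
\]
There is a nonzero $H\times H'$-invariant form $T$ on $\cS(\mathcal X)\otimes\Omega$ with
\[
\la\alpha_1(f_1\otimes\phi),\alpha_2(f_2\otimes\phi')\ra=T((\check f_1*f_2)\otimes\phi\otimes\phi').
\]
By Theorem \ref{dist}, $V=V'$ and $T$ is $\iota$-invariant. The left and right kernels of this pairing are $\ker\alpha_1$ and $\ker\alpha_2$. Invariance under $\iota$ shows that a fixed linear bijection carries the second onto the first. Thus $\ker\alpha_1$ does not depend on $\lambda_1$. By Schur's lemma, $\lambda_1$ is unique up to a scalar. \qed

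\section{Standard modules}\label{mackey}

Put $\m(\pi)=(\pi\otimes\bar\omega)_H$. In this section we are in case (U).

Let $V_K=\bigoplus_{|i|\le r}V_i$ be a grading by $L$-submodules, with $V_i\perp V_j$ unless $i+j=0$. The stabilizer $P$ of the subspaces $\bigoplus_{j\ge i}V_j$ has Levi subgroup $G_P=\prod_{i\ge1}GL(V_i)\times U(V_0)$. If $K\ne E$, put $L_1=L$. If $K=E$, let $L_1$ be the first factor of $L=E\times E$, and take $V_0=0$ and the $V_i$, $i>0$, to be $L_1$-spaces. Let $F_1$ be the fixed field of $\sigma\tau$ in $L_1$.

Call $P$ \emph{$\tau$-split} if the grading can be chosen with $\tau V_i=V_{-i}$. Then $Y_i=V_i$, for $i>0$, is skew-hermitian relative to $L_1/F_1$ for the form $\la v,\tau w\ra$. With $Y_0=V_0^\tau$ we have
\begin{equation}\label{open}
V=Y_0\oplus\bigoplus_{i\ge1}\mathrm{Res}_{L_1/E}Y_i,\qquad H_P:=P\cap H=\prod_{i\ge0}U(Y_i).
\end{equation}
The $\tau$-split conjugates of $P$ form open $H$-orbits in $P\backslash G$. By Witt's theorem, these orbits correspond to the tuples of isometry classes $(Y_i)$ of the given dimensions that satisfy \eqref{open}. For $i>0$, the pair $(GL(V_i),U(Y_i))$ is an instance of case (U) with $K=E$.

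\begin{theorem}\label{standard}
Let $\pi_P=\bigotimes_{i\ge0}\pi_i$ be an irreducible tempered representation of $G_P$. Let $I_s$ be induced from $\pi_{P,s}=\pi_0\otimes\bigotimes_{i\ge1}\pi_i|\det|^{s_i}$, where $\mathrm{Re}\,s_r\ge\dots\ge\mathrm{Re}\,s_1\ge0$. Then the sections supported on the $\tau$-split orbits give an isomorphism
\[
\bigoplus_{(Y_i)}(\pi_P\otimes\bar\omega)_{H_P}\xrightarrow{\ \sim\ }\m(I_s).
\]
In particular $m_V(I_s)=\sum_{(Y_i)}\prod_im_{Y_i}(\pi_i)$ is independent of $s$.
\end{theorem}

\begin{proof}
Filter $I_s$ by the finitely many $H$-orbits. Replacing $P$ by a conjugate, consider the orbit with stabilizer $Q=P\cap H$. By Shapiro's lemma, its contribution to the homology of $H$ is $H_*(Q,\mathcal A)$, where $\mathcal A=\delta_P^{1/2}\delta_Q^{-1}\pi_{P,s}\otimes\bar\omega$. For a $\tau$-split orbit, $H_0$ is the stated summand. It suffices to show that $H_*(Q,\mathcal A)=0$ for every other orbit.

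Choose the grading by a cocharacter of $T(K)$, where $T$ is a maximal torus of $Q$. It commutes with its $\tau$-conjugate, and we get a bigrading $V_K=\bigoplus V_{ij}$. Here $\tau V_{ij}=V_{ji}$, and $V_{ij}$ is dual to $V_{-i,-j}$. Let $\g_{ab}$ be the part of $\g$ of bidegree $(a,b)$. Then $\mathrm{Lie}(Q)_K=\bigoplus_{a,b\ge0}\g_{ab}$. The unipotent radical $Q_u$ corresponds to $(a,b)\ne(0,0)$. Define $R\subset V$ by $R_K=\bigoplus_{i+j>0}V_{ij}$. It is isotropic, and nonzero because the orbit is not $\tau$-split.

Let $Z\subset Q_u$ correspond to $\z_R\cap\bigoplus_{a,b>0}\g_{ab}$. It acts trivially on $\pi_{P,s}$. We claim that the quadratic forms $\la Yx,x\ra$, for $Y\in\mathrm{Lie}\,Z$, have no common nonzero zero $x\in R^*$. Suppose that $x_{ij}\ne0$, with $i+j<0$. Choose $u\in V_{-i,-j}$ with $\alpha=\la x,u\ra\ne0$. For $w=\sigma(c)\tau u$, with $c\in L$, the element $Y=\la\cdot,u\ra w+\la\cdot,w\ra u$ has bidegree $(-i-j,-i-j)$. So it lies in $(\mathrm{Lie}\,Z)_K$, and
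\[
\la Yx,x\ra=-\tr_{L/K}\big(\sigma(c)\,\alpha\,\sigma\tau(\alpha)\big).
\]
Since $\sigma\tau$ preserves each simple factor of $L$, this is nonzero for some $c$. The claim follows by $K$-linearity.

By (W3), $\omega_Z=\mu|\det|_E^{1/2}\boxtimes\omega_{R^\perp/R}$. The group $Q_u$ acts trivially on this space, since its Lie algebra raises $i+j$. The image of $Q_u$ in $G_P$ is the unipotent radical of the parabolic subgroup $P_1$ with roots in $\bigoplus_{b>0}\g_{0b}$. On a Levi subgroup of $Q$ we have $\delta_Q^2=\delta_P\delta_{P_1}$, because $\bigoplus_{a>0>b}\g_{ab}$ is dual to its $\tau$-conjugate. Therefore
\[
\mathcal A_{Q_u}=r_{P_1}(\pi_{P,s})\otimes\bar\omega_Z .
\]

Let $\varpi$ be a uniformizer of $F$, and let $\zeta\in H$ act on $V_{ij}$ by $\varpi^{\sgn(i+j)}$. It is central in the Levi subgroups of $Q$ and $P_1$, and it does not expand any root of $P_1$. By Casselman's criterion, its eigenvalues on $r_{P_1}(\pi_P)$ have absolute value at most $1$. Put $t_i=\mathrm{Re}\,s_i=-t_{-i}$, $t_0=0$ and $n_{ij}=\dim_FV_{ij}$. The twist by $s$ multiplies these absolute values by $|\varpi|^\nu$, where
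\[
\nu=\sum_{i>0}\sum_jn_{ij}t_i\sgn(i+j)=\frac14\sum_{i,j}n_{ij}(t_i+t_j)\sgn(i+j)\ge0 .
\]
On $\bar\omega_Z$, the element $\zeta$ acts by a scalar of absolute value $|\varpi|_E^{\dim R/2}<1$. Hence $\zeta$ satisfies a polynomial equation on $\mathcal A_{Q_u}$ that does not have $1$ as a root. But $H_*(Q,\mathcal A)=H_*(Q/Q_u,\mathcal A_{Q_u})$, and a central element acts trivially on homology. So the homology vanishes.
\end{proof}

\section{Tempered intertwinings and the spectral expansion}\label{spec}

We now treat cases (U) and (T) together. All elements of $\tH$ act on $\m(\pi)$ by the same operator $\epsilon(\tilde\pi)$, which is the identity in case (U).

In case (T), a twisted parabolic $\tP$ is also defined by a grading of $W_K$. Its $\tau$-split conjugates form one $H$-orbit. They give a decomposition \eqref{open} of $W$ into polarized spaces. Thus in both cases, for $\tau$-split proper $\tP$, the triple $(\tG_P,\tH_P,\omega)$ is a product of triples of the same case and of smaller rank.

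\subsection{Tempered intertwinings}
The coefficients of $\omega$ are bounded by a multiple of $\Xi_\omega(h)=\prod_i\min(|a_i|_E,|a_i|_E^{-1})^{1/2}$, where the $a_i$ are the Cartan coordinates of $h\in H$. On a split torus of $H$, the function $\Xi$ is, up to powers of $\varsigma$, the inverse of the volume density of $H$. Hence
\begin{equation}\label{conv}
\int_H\Xi(h)\Xi_\omega(h)\varsigma(h)^d\,dh<\infty\qquad\text{for all }d .
\end{equation}
So for tempered $\pi$ the formula $\cL_\pi(u,u')=\int_H\la hu,u'\ra\,dh$, with $u,u'\in\pi\otimes\bar\omega$, defines a hermitian form on $\m(\pi)$.

\begin{proposition}\label{nondeg}
The form $\cL_\pi$ is nondegenerate. In case (T), $\dim\m(\pi)=1$ for irreducible tempered $\pi$. In both cases, if $\pi=\Ind_P\pi_P$, then $\dim\m(\pi)$ is unchanged by unitary unramified twists of $\pi_P$. If $\tilde\pi=\Ind_{\tP}\tilde\pi_P$, then $\tr\epsilon(\tilde\pi)$ is the sum of the traces $\tr\epsilon(\tilde\pi_P)$ over the $\tau$-split orbits.
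\end{proposition}

\begin{proof}
The sections supported on a $\tau$-split orbit give a subspace $\mathrm{ind}_{H_P}^H(\pi_P\otimes\bar\omega)$ of $\pi\otimes\bar\omega$. On it, Fubini's theorem gives
\begin{equation}\label{isom}
\cL_\pi(u,u')=\cL_{\pi_P}\Big(\int_{H_P\backslash H}u,\int_{H_P\backslash H}u'\Big).
\end{equation}
Different orbits give orthogonal subspaces.

\emph{Case (U).} By \eqref{isom} and Theorems \ref{one} and \ref{standard}, it suffices to show that $\cL_\pi\ne0$ when $\pi$ is square-integrable and there is a nonzero $\beta\in\Hom_H(\pi,\omega)$. We claim that $g\mapsto\beta(\pi(g)v)$ lies in $L^2(H\backslash G,\omega)$.

Use (Q3). Let $A$ be one of the tori, let $a$ run through a closed chamber of $A$, and let $J$ be a small compact open subgroup. The centralizer of $A$ in $H$ has the form \eqref{open}. By (W4), the vectors $\beta(\pi(a)v)$ lie in a fixed finite-dimensional space. For the $\tau$-split parabolic $P$ attached to the chamber, every such $a^{-1}(P\cap J)a$ fixes $v$. Moreover $(H\cap J)(P\cap J)$ contains an open subgroup of $G$. So each coordinate $\la\beta(\pi(a)v),\phi\ra$ equals an ordinary matrix coefficient of $\pi$. Finally, $\vol(H\backslash HaJ)\ll\vol(JaJ)$. This proves the claim.

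The coefficients $c$ of compactly supported sections of $L^2(H\backslash G,\omega)$ lie in $\mathcal C(G)$, as shown in \S\ref{expansion}. Since $\pi$ occurs in this space, a matrix coefficient of $\pi^\vee$ acts nontrivially on it, and so pairs nontrivially with some $c$. Unfolding this pairing gives a nonzero value of $\cL_\pi$.

\emph{Case (T).} Section \ref{GK}, applied to the split algebra $E\times E$ over $E$, gives $\dim\m(\pi)\le1$. We show that $\cL_\pi\ne0$ by using Howe vectors. Let $P_n$ be the mirabolic subgroup fixing the row vector $e_n$, let $\varpi$ be a uniformizer of $E$, and let $m$ be large. Choose a character $\psi_L$ of $L/E$ of conductor $\varpi^{2m}\cO_L$. On $J=P_n(L)\cap(1+\varpi^mM_n(\cO_L))$ consider the character $\psi_J(j)=\psi_L(\sum j_{i,i+1})$. As $\pi$ is generic, its restriction to $P_n(L)$ contains the compactly induced Whittaker representation. So $\pi$ contains a nonzero $(J,\psi_J)$-eigenvector $w$.

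If $g\in P_n(L)$ and $\la\pi(g)w,w\ra\ne0$, then $g$ intertwines $\psi_J$. So $gYg^{-1}=Y'$ for two matrices that, outside their last columns, are congruent modulo $\varpi^m$ to the lower shift matrix. Matrices supported in the last column are stable under $P_n$. We may therefore assume that all of $Y$ is congruent to the shift matrix. Comparing characteristic polynomials gives the same for $Y'$. The equations $e_nY'^jg=e_nY^j$ then force $g\in J$.

Let $\phi$ be the characteristic function of $e_nJ_1$, where $J_1\subset H$ is a small open subgroup fixing $w$. The integrand of $\cL_\pi(w\otimes\phi,w\otimes\phi)$ is supported on $J_1(J\cap H)J_1$. It is nonnegative there, and positive at $1$. Hence $\cL_\pi\ne0$.

Finally, tempered induction is irreducible for $GL_n$. So \eqref{isom} shows that $\m(\pi_P)\to\m(\pi)$ is an isomorphism of lines, and it is $\tH_P$-equivariant.
\end{proof}

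Put $\varepsilon(M)=\epsilon(\frac12,\As(M)\mu^{-1},\psi_{E,e})$. This is a sign, since $\As(M)\mu^{-1}$ is conjugate-symplectic.

\begin{proposition}\label{root}
For $\tilde\Pi$ as in (L2), $\epsilon(\tilde\Pi)=c\,\varepsilon(M)$, where $c\ne0$ depends only on $n$ and $\det M$.
\end{proposition}

\begin{proof}
Use the Whittaker model for $\psi\circ\tr_{L/F}(k\,\cdot)$, where $k\in K^\times$ has trace zero. This character is $\sigma$-invariant and trivial on $E$. The dual of $\m(\Pi)$ is spanned by the convergent nonzero integral
\[
Z(w\otimes\phi)=\int_{N_n(E)\backslash GL_n(E)}w(h)\phi(e_nh)\bar\mu(\det h)|\det h|_E^{1/2}\,dh .
\]
This is the Asai integral at $\frac12$, or the Rankin--Selberg integral if $K=E$. Up to constants, $\vartheta$ sends $w$ to $w(\vartheta^{-1}\cdot\vartheta)$, and sends $\phi$ to its Fourier transform composed with $\sigma$ and $J_n$. After changing variables by $\sigma$ and by a signed permutation matrix, $Z(\vartheta(w\otimes\phi))$ becomes the dual integral in the local functional equation. By \cite{BP21} and \cite{JPSS}, that integral is $\gamma(\frac12,\As(M)\mu^{-1},\psi_E)Z(w\otimes\phi)$, up to a constant depending only on $n$ and the central character. The two $L$-factors in $\gamma$ are finite and cancel, by conjugate self-duality. Changing $\psi_E$ to $\psi_{E,e}$ involves only $n$ and $\det M$.
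\end{proof}

\subsection{The spectral expansion}\label{expansion}
\begin{lemma}\label{support}
Let $f\in\cS(\tG)$ be strongly cuspidal, and let $J'\subset G$ be a compact open subgroup. There is $C>0$ such that $\int_{J'}f(gjyg^{-1})\,dj=0$ whenever $\varsigma(g)>C\varsigma(y)$.
\end{lemma}

\begin{proof}
Suppose not. By the Cartan decomposition, after conjugating $f$ and shrinking $J'$, there are counterexamples $(a_\nu,y_\nu)$ with $a_\nu$ in a fixed split torus and $\varsigma(a_\nu)/\varsigma(y_\nu)\to\infty$. We may assume that $\log|a_\nu|/\varsigma(a_\nu)$ converges to a real cocharacter $\lambda$ that does not centralize $\tG$. Let $U\subset G$ be the unipotent subgroup expanded by $\lambda$.

Changing $y_\nu$ within $J'y_\nu$, we may assume that $\int_{U\cap J'}f(a_\nu uy_\nu a_\nu^{-1})\,du\ne0$. We may also assume that $a_\nu y_\nu a_\nu^{-1}$ lies in the support of $f$ and converges to some $y'$. The entries of $y_\nu$ in $GL(W_K)$ are $e^{o(\varsigma(a_\nu))}$. So the entries of $y'$ contracted by $\lambda$ vanish, and $y'$ lies in the proper twisted parabolic defined by $\lambda$. The groups $a_\nu(U\cap J')a_\nu^{-1}$ exhaust $U$. For large $\nu$, the integral is thus a multiple of $\int_Uf(uy')\,du=0$, a contradiction.
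\end{proof}

The next proof is a variant of the argument of \cite[Chapter 9]{BP20}.

\begin{theorem}\label{spectral}
There is a linear form $\ell_{\tH}$ on $\cQ$, commuting with the integrals that define wave packets, with the following properties.
\begin{enumerate}
\item $\ell_{\tH}(\Theta_{\tilde\pi})=\tr\epsilon(\tilde\pi)$ for tempered $\tilde\pi$.
\item If $f\in\cS(\tG)$ is strongly cuspidal and $x\mapsto\tr\bar\omega(f^x|_{\tH})$ has compact support on $H\backslash G$, then $\ell_{\tH}(\theta_f)=\int_{H\backslash G}\tr\bar\omega(f^x|_{\tH})\,dx$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal M=\mathrm{ind}_H^G\bar\omega$, with its inner product and its action $R$ of $G\cup\tG$. Put $c_{\varphi,\varphi'}(g)=(R(g)\varphi,\varphi')$. On $G$, this function is dominated by a measure $\Xi_\omega\,dh$ on $H$, convolved on both sides with test functions. The same holds if we put absolute values inside the integral defining it. By \eqref{conv}, these coefficients and their majorants are integrable against $\Xi\varsigma^d$ for all $d$. Being bi-invariant under an open subgroup, they are Schwartz functions.

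For tempered $\pi$, define $u_\varphi:\pi\to\m(\pi)$ by $u_\varphi v=\int_{H\backslash G}\pi(x)v\otimes\varphi(x)\,dx$. The images of these maps span $\m(\pi)$. Taking adjoints with respect to $\cL_\pi$ and unfolding gives
\[
\pi(c_{\varphi,\varphi'}|_G)=u_{\varphi'}^*u_\varphi,\qquad\tilde\pi(c_{\varphi,\varphi'}|_{\tG})=u_{\varphi'}^*\epsilon(\tilde\pi)u_\varphi .
\]

\emph{A test function.} Let $\Sigma$ be a finite $\tG$-stable union of the compact families of representations induced from discrete series. By Proposition \ref{nondeg}, $\dim\m(\pi)$ is locally constant on $\Sigma$. Rank is lower semicontinuous, so there are finitely many $\varphi_i$ such that $u=(u_{\varphi_i})_i$ is surjective for all $\pi\in\Sigma$. The hermitian operator $u^*u$ then has locally constant rank. Its generalized inverse is smooth in $\pi$ and commutes with intertwining operators. By Harish-Chandra's Plancherel theorem \cite{Wa03}, this inverse is $(\pi(S_{ij}))_{i,j}$ for some $S_{ij}\in\mathcal C(G)$ whose Fourier transforms vanish outside $\Sigma$. Thus
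\begin{equation}\label{frame}
\sum_{i,j}u_{\varphi_i}\pi(S_{ij})u_{\varphi_j}^*=1_{\m(\pi)}\qquad(\pi\in\Sigma).
\end{equation}
Put $p_\Sigma=\sum_{i,j}S_{ij}*c_{\varphi_i,\varphi_j}|_{\tG}\in\mathcal C(\tG)$. By \eqref{frame}, $\Theta_{\tilde\pi}(p_\Sigma)=\tr\epsilon(\tilde\pi)$ whenever the constituents of $\pi$ occur in $\Sigma$. For $\theta\in\cQ$, the number $\ell_{\tH}(\theta)=\theta(p_\Sigma)$ is therefore independent of $\Sigma$ once $\Sigma$ is large. This proves (1).

\emph{The truncated trace.} Let $f$ be bi-invariant under $J$, and let $\Sigma$ contain all families with $J$-fixed vectors. For $\varphi\in\mathcal M^J$, taking Fourier transforms and using \eqref{frame} gives
\[
c_{\varphi,\varphi}|_{\tG}=\sum_{i,j}c_{\varphi_i,\varphi}|_G*S_{ij}*c_{\varphi,\varphi_j}|_{\tG}.
\]
The elements of $\mathcal M$ are sections over $H\backslash G$. In case (T), we regard them instead as sections of a line bundle over $X^*\times^HG$. Let $B$ be a compact open $J$-invariant subset of this base, disjoint from the zero section in case (T). The space of $J$-invariant sections supported on $B$ is finite-dimensional. Sum over an orthonormal basis of it, and put $v=g_2g_1$ in the resulting integral over $(g_1,g_2)\in G\times\tG$. We obtain
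\begin{equation}\label{trunc}
\tr(1_BR(f))=\sum_{i,j}\int_{\tG}\int_Gk_{ij}(g,v)\,\big(R(vg^{-1})1_BR(g)\varphi_i,\varphi_j\big)\,dg\,dv,
\end{equation}
where $k_{ij}(g,v)=\int_Gf(gsvg^{-1})S_{ij}(s)\,ds$. The projector onto $J$-invariants has been dropped, since $f$ is left $J$-invariant. The inner product in \eqref{trunc} is bounded, independently of $g$ and $B$, by a majorant of the above type evaluated at $v$. In case (T), first write $vg^{-1}\in\vartheta G$ and replace $\varphi_j$ by $R(\vartheta)^{-1}\varphi_j$.

\emph{Passage to the limit.} By Lemma \ref{support}, only those $s$ with $\varsigma(g)\ll\varsigma(s)\varsigma(v)$ contribute to $k_{ij}(g,v)$. For them, $|S_{ij}(s)|\ll\Xi(s)\varsigma(v)^d\varsigma(g)^{-d}$. We use twice the doubling principle $\int_J\Xi(g_1jg_2)\,dj\ll\Xi(g_1)\Xi(g_2)$. For large $d$ this gives
\begin{align*}
\int_G|k_{ij}(g,v)|\,dg&\ll\varsigma(v)^d\int_G\varsigma(g)^{-d}\int_{\tG}|f(y)|\,\Xi(g^{-1}ygv^{-1})\,dy\,dg\\
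&\ll\varsigma(v)^d\,\Xi(v)\int_G\Xi(g)^2\varsigma(g)^{-d}\,dg\ll\varsigma(v)^d\,\Xi(v).
\end{align*}
The same estimate shows that the formula in (Q1) computes $\theta_f$ on Schwartz functions. By dominated convergence, as $B$ exhausts the base, the right side of \eqref{trunc} tends to
\[
\int_G\int_{\tG}f(gyg^{-1})p_\Sigma(y)\,dy\,dg=\theta_f(p_\Sigma).
\]
The left side is the integral over $B$ of the trace of the kernel of $R(f)$ on the diagonal. In case (T) we exhaust the fibres $X^*$ first. The limit is then the integral in (2).
\end{proof}

\section{Geometric expansion}\label{geom}

In case (T), put $\ell=\ell_{\tH}$ and
\[
\ell_z(\theta)=\int_{\Ga(\tH)}\theta(y)\overline{\Theta_W(y)}\,|\det(y-1)|_E^z\,dy .
\]
In case (U), let $\ell$ and $\ell_z$ be the sums of the corresponding expressions over the two spaces $V$, with weights $\mu(\det V)$. The integral converges for $\mathrm{Re}\,z>0$. Indeed, $D^{\tH}=(D^{\tG})^{1/2}$ on $\tH$, and $|t-1|^{z-1/2}$ is integrable on a torus $U(1)$. Call $\theta\in\cQ$ \emph{good} if $\ell_z(\theta)$ extends holomorphically to $z=0$, with $\ell_0(\theta)=\ell(\theta)$.

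\begin{theorem}\label{geometric}
In both cases, every element of $\cQ$ is good.
\end{theorem}

This contains Theorem \ref{introgeom}. We prove it together with Theorem \ref{identity} below, by induction on the rank, for all $(F,E,K,\psi,\mu)$ at once. \emph{Until the end of \S\ref{end}, both theorems are assumed in ranks less than $n$.}

\subsection{Parabolic induction}
\begin{lemma}\label{induced}
Properly induced tempered characters and wave packets are good. Hence so is every $\theta\in\cQ$ that vanishes on the regular elliptic set of $\tG$.
\end{lemma}

\begin{proof}
For regular $y$, the value $D^{\tG}(y)^{1/2}\Theta_{\Ind\tilde\pi_P}(y)$ is the sum of $D^{\tG_P}(y)^{1/2}\Theta_{\tilde\pi_P}(y)$ over the conjugates of $\tP$ containing $y$. Let $y\in\Ga(\tH)$. Such a conjugate is defined by a split cocharacter $\lambda$ of $G_y=H_y(K)$. Since $H_y$ is compact, $\lambda+\tau\lambda=0$, so the conjugate is $\tau$-split. It follows that
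\[
\int_{\Ga(\tH)}\Theta_{\Ind\tilde\pi_P}\overline{\Theta_W}\,|\det(y-1)|_E^z=\sum_{\tau\text{-split orbits}}\int_{\Ga(\tH_P)}\Theta_{\tilde\pi_P}\overline{\Theta_W}\,|\det(y-1)|_E^z .
\]
Proposition \ref{nondeg} gives the matching formula for $\ell_{\tH}$. On $\tH_P$, the function $\Theta_W$ is the product of the corresponding functions for the factors. In case (U), $\mu(\det V)$ is a fixed multiple of the product of the weights of the $Y_i$. So the induction hypothesis gives the assertion for induced characters. Unramified characters of $\tG_P$ are constant on $\tH_P$, so it also holds for wave packets. The last statement follows from (Q2).
\end{proof}

\subsection{Descent to elliptic semisimple elements}
Let $x\in\tG$ be elliptic semisimple, and let $\cU\subset\g_x$ be a small invariant open and closed neighborhood of $0$. Let $\theta$ be a quasi-character supported in $\cU$. We transport it to $\tG$ by $Y\mapsto xe^Y$ and conjugation, and call the result a \emph{local} quasi-character at $x$.

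By (Q1), $\theta=\theta_{f_x}$ for a strongly cuspidal $f_x$ supported in $\cU$. Choose $\beta\in\cS(G)$ of integral one, and put
\[
f(g^{-1}xe^Yg)=\int_{G_x}\beta(u^{-1}g)f_x^u(Y)\,du ,
\]
extended by zero. Since $x$ is elliptic, a proper twisted parabolic containing $x$ meets $G_x$ in a proper parabolic subgroup. So $f$ is strongly cuspidal; compare \cite[Proposition 5.7.1]{BP20}. By (Q1) and Fubini's theorem, $\theta_f$ is the transported quasi-character. In particular, local quasi-characters lie in $\cQ$.

Let $y$ run over the finitely many $H$-classes in $\tH$ that are $G$-conjugate to $x$. In case (U) we include both spaces $V$. Each $H_y$ has compact centre. We transport $\cU$, $\theta$ and $f_x$ to $\g_y$, and write $f_y$ for the last of these. For small $\cU$, the $G$-conjugates of $x\exp\cU$ meet $\tH$ in the disjoint union of the $H$-conjugates of the sets $y\exp(\cU\cap\h_y)$. This holds because the map on semisimple classes is proper with finite fibres. Let $\bar\Phi_y$ denote $\Phi_y$ formed with $\bar\psi$.

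\begin{lemma}\label{compact}
The function $u\mapsto\bar\Phi_y(f_y^u|_{\h_y})$ has compact support on $H_y\backslash G_y$.
\end{lemma}

\begin{proof}
By (Q3), after conjugating $f_y$, it suffices to consider a sequence $a\to\infty$ in a split torus $A$ inverted by $\tau$. We may assume that the absolute value of each root of $a$ tends to $0$, tends to $\infty$, or is constant. This gives $\g_y=\mathfrak n\oplus\mathfrak l\oplus\tau\mathfrak n$, where $\mathfrak n\ne0$ is expanded by $\mathrm{Ad}(a^{-1})$. Write $Y\in\h_y$ as $Y_0+N+\tau N$, with $Y_0\in\mathfrak l\cap\h_y$ and $N\in\mathfrak n$. Far along the sequence, $f_y^a(Y)=f_y^a(Y_0+N)$. On the support of this function, $N$ tends to $0$.

The function $f_y^a$ is invariant under a fixed lattice in the centralizer of $A$ in $\mathfrak u(W_1)$. This centralizer has the form \eqref{open}, so its moment map on $W_1$ is proper. Hence only $v$ in a fixed compact set contribute to $\bar\Phi_y$. For these $v$ we eventually have $\psi(\la(N+\tau N)v,v\ra)=1$ on the support. The integral over $N$ then vanishes by strong cuspidality.
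\end{proof}

Put $c_y=D^{\tH}(y)\overline{\Theta_{W'}(y)}$, multiplied by $\mu(\det V)$ in case (U). By \eqref{symbol},
\begin{equation}\label{cy}
c_y=c(x)\,\mu(\det W_1),
\end{equation}
where $c(x)$ does not depend on $y$. Lemmas \ref{local} and \ref{compact} show that Theorem \ref{spectral}(2) applies to $f$. Unfolding the integral there gives
\begin{equation}\label{descent}
\ell(\theta)=\sum_yc_y\int_{H_y\backslash G_y}\bar\Phi_y(f_y^u|_{\h_y})\,du .
\end{equation}
Directly from the definition, we also have
\begin{equation}\label{descentz}
\ell_z(\theta)=\sum_yc_y|\det(y-1|W')|_E^z\int_{\Ga(\h_y)}\theta(Y)\overline{\Theta_{W_1}(e^Y)}\,|\det(Y|W_1)|_E^z\,dY .
\end{equation}

\subsection{Homogeneity}
\begin{proposition}\label{approx}\leavevmode
\begin{enumerate}
\item In case (U), $\ell_z(\theta)$ is holomorphic at $0$ for all $\theta\in\cQ$. There are constants $a_\cO$ such that
\[
\ell(\theta)=\ell_0(\theta)+\sum_{\cO\text{ regular}}a_\cO\,c_{\theta,\cO}(1).
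\]
They vanish if $n$ is odd or $K=E$. Otherwise $a_{\cO_1}+a_{\cO_2}=0$.
\item If these constants vanish, then Theorem \ref{geometric} holds in case (T) in rank $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
The elliptic semisimple classes of $\tG$ form a compact set. By Lemma \ref{induced} and a partition of unity, it suffices to consider finite sums of local quasi-characters.

For an elliptic $x$ conjugate to some $y\in\tH$, write $H_y=U(W_1)\times H'$ and $n_1=\dim W_1$. Put $r(x)=\dim H_y+n_1$. If there is no such $y$, put $r(x)=0$. Let $\z'$ be the centre of $\h'$, regarded as a subspace of the centre of $\g_x$. It does not depend on $y$, since the groups $H_y$ are inner forms of each other. For semisimple $Y\in\cU$ with $xe^Y$ elliptic, we have $r(xe^Y)\le r(x)$. When $r(x)>0$, equality forces $Y\in\z'$.

We show, by induction on $r$, that a sum of local quasi-characters is good if it vanishes near all elliptic classes with $r(x)>r$. In case (U) we stop before $x=1$, which is the unique point where $r(x)$ is maximal. By compactness, each step reduces to a local quasi-character $\theta$ at one point $x$ with $r(x)=r$. For $r=0$, both sides vanish. Let $r>0$.

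Let $\mathfrak c$ be the orthogonal complement of $\z'$ in $\g_x$. We take $\cU=\cU_{\z'}\times\cU_{\mathfrak c}$, with $\cU_{\mathfrak c}$ stable under multiplication by $\cO_F$. Quasi-characters that vanish near $\z'$ are good by the induction on $r$. So we may assume that
\[
\theta(Z+Y)=a(Z)\,1_{\cU_{\mathfrak c}}(Y)\,\hat j(\cO,Y)\qquad(Z\in\z',\ Y\in\mathfrak c),
\]
with $a$ locally constant. For a square $t$ with $|t|<1$, put $\theta_t(Z+Y)=\theta(Z+t^{-1}Y)$. This scaling preserves strong cuspidality and each $\h_y$. Formulas \eqref{descent} and \eqref{descentz} give
\[
\ell(\theta_t)=|t|^d\ell(\theta),\qquad\ell_z(\theta_t)=|t|^{d+2n_1z}\ell_z(\theta),\qquad d=\dim H_y-\dim\z'-n_1 .
\]
With $d_\cO=\frac12\dim_F\cO$, the function $\theta_t-|t|^{d_\cO}\theta$ vanishes near $\z'$, so it is good. That is,
\begin{equation}\label{homog}
(|t|^{d+2n_1z}-|t|^{d_\cO})\,\ell_z(\theta)\ \text{ is holomorphic at $0$, with value }\ (|t|^d-|t|^{d_\cO})\,\ell(\theta).
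\end{equation}
If $d\ne d_\cO$, it follows that $\theta$ is good. Now $d_\cO\le\dim H_y-n$, so
\[
d-d_\cO\ge\operatorname{rank}H'-\dim\z'\ge0 .
\]
Equality holds throughout only when $\cO$ is regular and $H'$ is a torus.

Suppose that $H'$ is a torus. If $n_1=0$, then $G_y$ is a compact torus and $\theta=\vol(G_y)f_y$. Formulas \eqref{descent} and \eqref{descentz} then agree at $z=0$.

If $n_1>0$, we may write $\theta=\theta_1\otimes a'$ on $\g_x=\mathfrak u(W_{1,K})\oplus\h'_K$. Changing the isometry class of $W_1$, while keeping the complementary part of $y$ fixed, does not change the class of $y$ over $K$. So the sum over $y$ factors into a sum over the two spaces $W_1$ and a sum over the complementary part. By \eqref{cy}, formulas \eqref{descent} and \eqref{descentz} become
\[
\ell(\theta)=C\,\ell^{(n_1)}(\theta_1),\qquad\ell_z(\theta)=C\,|\det(y-1|W')|_E^z\,\ell_z^{(n_1)}(\theta_1),
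\]
with the same constant $C$. The superscript refers to case (U) in rank $n_1$, with $\theta_1$ local at the identity. If $n_1<n$, then $\theta$ is good by the induction on the rank. If $n_1=n$ in case (T), it is good under the hypothesis of (2). This proves (2).

It remains to treat $x=1$ in case (U). Here $\z'=0$, and the terms with non-regular $\cO$ are good by \eqref{homog}. For regular $\cO$, statement \eqref{homog} says that $(|t|^{2nz}-1)\ell_z(\theta)$ vanishes at $0$. So $\ell_z(\theta)$ is holomorphic there, and we obtain the formula in (1).

For $n\ge2$, apply this formula to a unitary principal series. It is good by Lemma \ref{induced}, and its regular coefficients are all $1$. Hence $\sum a_\cO=0$. For $n=1$, repeat the scaling argument with a non-norm $t$. This exchanges the two spaces $V$, so it multiplies $\ell$ by $-1$ and $\ell_z$ by $-|t|^{2z}$. Thus $\theta$ is good.
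\end{proof}

\section{Endoscopic transfers and the twisted Gan--Gross--Prasad conjecture}\label{endo}

\subsection{A reformulation}
Put $u_n=\mu(e)^{n^2}\omega_{K/F}(e^2)^{n(n-1)/2}$. Part (3) of Conjecture \ref{conj} then reads $\mu(\det V)=u_n\varepsilon(M)$.

\begin{theorem}\label{identity}
In case (U), for every tempered $M$ and every $s$,
\begin{equation}\label{star}
\ell(\theta_{M,s})=u_n\,\varepsilon(M_+)\varepsilon(M_-).
\end{equation}
\end{theorem}

\begin{lemma}\label{equiv}
For a tempered $M$, the identities \eqref{star} for all $s$ are equivalent to parts (2)--(4) of Conjecture \ref{conj}.
\end{lemma}

\begin{proof}
The sign
\[
\varepsilon(M_1+M_2)\varepsilon(M_1)\varepsilon(M_2)=\epsilon(\tfrac12,\Ind_L^E(M_1\otimes{}^\tau M_2)\mu^{-1},\psi_{E,e})
\]
is symmetric and bi-additive in $(M_1,M_2)$. Hence the character $\chi$ in (4) satisfies $\chi(s)=\varepsilon(M)\varepsilon(M_+)\varepsilon(M_-)$. By Fourier inversion on $A_M$, the identities \eqref{star} say that
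\[
\sum_V\mu(\det V)\,m_V(\pi(M,\eta))=u_n\varepsilon(M)\,\delta_{\eta,\chi}.
\]
The two values of $\mu(\det V)$ are opposite. By Theorem \ref{one}, this is equivalent to (2)--(4).
\end{proof}

Thus \eqref{star} is known in the following cases, for every $p$:
\begin{itemize}
\item $K\ne E$, and $M$ is a sum of conjugate self-dual characters of parity $(-1)^{n-1}$ \cite{CG};
\item $K=E$, and $M$ is a sum of unitary characters \cite[\S5]{GGP23}.
\end{itemize}
Every possible value of $\det M$ occurs among these examples.

\subsection{End of the proof of Theorems \ref{geometric} and \ref{identity}}\label{end}
Let $\mathcal E_n$ be the space of elliptic stable classes $\xi=(C,y)$ in rank $n$. Give it the measure that is locally the Haar measure of mass one on the norm-one torus of $C$. In case (U),
\begin{equation}\label{param}
\ell_z(\theta)=\gamma^{-n}\int_{\mathcal E_n}\sum_{c\in\{\pm1\}^I}(D^G)^{1/2}\theta(C,y,c)\,\frac{\bar\mu(\det(y-1))}{|\det(y-1)|_E^{1/2-z}}\,d\xi .
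\end{equation}

\emph{Step 1: the endoscopic terms.} Let $K\ne E$ and $n_\pm>0$. We follow the computation in \cite{Le2}. Insert (L3) into \eqref{param}. Each algebra $F_i\otimes K$ is either a field or $F_i\times F_i$. If a partition separates the two factors of a split one, its term is odd in $c_i$ and cancels in the sum over $c$.

The remaining partitions are defined over $F$. For them, the signs in (L3) above an index $i\in I_-$ have product
\[
\omega_{F_iE/F_i}\big(N_{F_i\otimes K/F_i}(c_ir_x(y_i))\big)=1,
\]
because $c_ir_x(y_i)\in F_i$. Let $\nu_\pm$ be the restriction of $\mu_\pm$ to $E^\times$. It is trivial on $F^\times$, and $\det(1+y_\pm)/\det(y_\pm-1)$ lies in $e^{n_\pm}F^\times$. So $\mu_\pm(\det(1+y_\pm))$ is a constant multiple of $\nu_\pm(\det(y_\pm-1))$.

The map $\mathcal E_{n_+}\times\mathcal E_{n_-}\to\mathcal E_n$ preserves measures locally, and $2^{|I|}=2^{|I_+|}2^{|I_-|}$. Hence $\ell_z(\theta_{M,s})$ is a constant times the product of the two integrals $\ell_z(\theta_{M'_\pm})$, formed in ranks $n_\pm$ with the characters $\mu\nu_\pm^{-1}$. Since $\As(M'_\pm)\nu_\pm=\As(M_\pm)$, the induction hypothesis gives
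\begin{equation}\label{kappa}
\ell_0(\theta_{M,s})=\kappa_{n_+,n_-}\,\varepsilon(M_+)\varepsilon(M_-),
\end{equation}
with a constant that does not depend on $M$.

\emph{Step 2: the regular nilpotent terms.} Suppose that $n$ is even and $K\ne E$. Fix a sum $M_+$ of $n-1$ conjugate-symplectic characters, and let $M_-$ be another such character. Combining the known cases of \eqref{star} with \eqref{kappa}, (L4) and Proposition \ref{approx}, we get
\[
(u_n-\kappa_{n-1,1})\,\varepsilon(M_+)\varepsilon(M_-)=a_{\cO_1}-a_{\cO_2}.
\]
As $M_-$ varies, its restriction to $E^\times$ runs over all characters of $E^\times/F^\times$. Both signs $\varepsilon(M_-)$ occur, by the case $n=1$ of the conjecture and the nonvanishing of both Weil representations of $U(1)$. So $a_{\cO_1}=a_{\cO_2}$, and both are zero. Proposition \ref{approx} now gives Theorem \ref{geometric} in rank $n$, in both cases.

For all $n_\pm>0$, comparing \eqref{kappa} with the known cases shows that $\kappa_{n_+,n_-}=u_n$. This proves \eqref{star} when $n_\pm>0$.

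\emph{Step 3: the stable term.} If $n_+=0$ or $n_-=0$, then $\theta_{M,s}=\theta_M$. Let $\tilde\Pi$ be as in (L2). The map $\Ga(\tH)\to\mathcal E_n$ sending $b$ to the type $\xi=(C,y)$ of $b^2|_X$ has $2^{|I|}$ points in each fibre. Its Jacobian is constant, and $D^{\tH}(b)$ is a constant multiple of the discriminant of $y$ in a unitary group over $F$. Moreover $\det(b-1)=\det(1-b^2|_X)$.

By (L2), \eqref{symbol} and \eqref{param}, the integral $\ell_z(\Theta_{\tilde\Pi})$ of case (T) is a multiple of the integral $\ell_z(\theta_M)$ of case (U). The factor is nonzero and depends only on $n$ and $\det M$. Theorem \ref{geometric} and Proposition \ref{root} give
\[
\ell(\theta_M)=c(n,\det M)\,\varepsilon(M).
\]
The known cases show that $c(n,\det M)=u_n$ for every value of $\det M$. This completes the induction. \qed

\subsection{Proof of Theorem \ref{main}}
Part (1) is contained in Theorem \ref{one}. For tempered $M$, parts (2)--(4) follow from Theorem \ref{identity} and Lemma \ref{equiv}.

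Let $M$ be generic. By (L1), the members of $\Pi_M$ are standard modules $I_s$ as in Theorem \ref{standard}, where $\pi_0$ runs over a tempered packet $\Pi_{M_0}$ and $A_M=A_{M_0}$. If $K=E$, we first twist by a power of $|\det|$ to make the exponents nonnegative; this changes neither side of the conjecture.

Replace $s$ by a generic purely imaginary vector $s'$. We obtain a tempered parameter $M'$ with the same component group. Its packet consists of the representations $I_{s'}$, with the same labels. By Theorem \ref{standard}, $m_V(I_s)=m_V(I_{s'})$.

It remains to compare the formulas in (3) and (4). In $\As(M)\mu^{-1}$ and $\As(M/M_i)\mu^{-1}$, the summands that depend on $s$ occur in pairs
\[
N|\cdot|^{\alpha(s)}\oplus{}^\sigma N^\vee|\cdot|^{-\alpha(s)},
\]
with $\alpha$ a linear form. The two members of a pair have the same dimension and conductor. So the determinant and the $\epsilon$-factor of the pair do not depend on $s$. The formulas for $M$ and $M'$ therefore agree, and (2)--(4) hold for $M$. \qed

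\begin{thebibliography}{GGP23}
\bibitem[AG]{AG} A. Aizenbud and D. Gourevitch, \emph{Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet--Rallis's theorem}, Duke Math. J. 149 (2009).
\bibitem[AGRS]{AGRS} A. Aizenbud, D. Gourevitch, S. Rallis and G. Schiffmann, \emph{Multiplicity one theorems}, Ann. of Math. 172 (2010).
\bibitem[Ar]{Ar93} J. Arthur, \emph{On elliptic tempered characters}, Acta Math. 171 (1993).
\bibitem[At]{At} H. Atobe, \emph{On the uniqueness of generic representations in an $L$-packet}, IMRN (2017).
\bibitem[BO]{BO} Y. Benoist and H. Oh, \emph{Polar decomposition for $p$-adic symmetric spaces}, IMRN (2007).
\bibitem[BP15]{BP15} R. Beuzart-Plessis, \emph{Endoscopie et conjecture locale raffin\'ee de Gan--Gross--Prasad pour les groupes unitaires}, Compos. Math. 151 (2015).
\bibitem[BP20]{BP20} R. Beuzart-Plessis, \emph{A local trace formula for the Gan--Gross--Prasad conjecture for unitary groups: the archimedean case}, Ast\'erisque 418 (2020).
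\bibitem[BP21]{BP21} R. Beuzart-Plessis, \emph{Archimedean theory and $\epsilon$-factors for the Asai Rankin--Selberg integrals}, arXiv:1812.00053.
\bibitem[BW]{BW} R. Beuzart-Plessis and C. Wan, \emph{A local twisted trace formula for Whittaker induction of coregular symmetric pairs: the geometric side}, arXiv:2312.10845.
\bibitem[CG]{CG} R. Chen and W. T. Gan, \emph{Twisted Gan--Gross--Prasad conjecture for certain tempered $L$-packets}, arXiv:2205.06775.
\bibitem[CSW]{CSW} F. Chen, B. Sun and Y. Weng, \emph{Vector-valued Gelfand--Kazhdan criterion}, arXiv:2601.23199.
\bibitem[GGP12]{GGP12} W. T. Gan, B. Gross and D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).
\bibitem[GGP23]{GGP23} W. T. Gan, B. Gross and D. Prasad, \emph{Twisted GGP problems and conjectures}, Compos. Math. 159 (2023).
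\bibitem[GI]{GI} W. T. Gan and A. Ichino, \emph{The Gross--Prasad conjecture and local theta correspondence}, Invent. Math. 206 (2016).
\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).
\bibitem[Ku]{Ku} S. Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994).
\bibitem[Le1]{Le1} N. H. Le, \emph{The local twisted Gan--Gross--Prasad conjecture for $GL(V)/U(V)$}, arXiv:2504.21002.
\bibitem[Le2]{Le2} N. H. Le, \emph{The local twisted Gan--Gross--Prasad conjecture for $U(V_K)/U(V)$}, arXiv:2511.01301.
\bibitem[MVW]{MVW} C. M\oe glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291 (1987).
\bibitem[MW87]{MW87} C. M\oe glin and J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196 (1987).
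\bibitem[MW12]{MW12} C. M\oe glin and J.-L. Waldspurger, \emph{La conjecture locale de Gross--Prasad pour les groupes sp\'eciaux orthogonaux: le cas g\'en\'eral}, Ast\'erisque 347 (2012).
\bibitem[MW18]{MW18} C. M\oe glin and J.-L. Waldspurger, \emph{La formule des traces locale tordue}, Mem. Amer. Math. Soc. 251 (2018).
\bibitem[Mok]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem[Sun]{Sun} B. Sun, \emph{Multiplicity one theorems for Fourier--Jacobi models}, Amer. J. Math. 134 (2012).
\bibitem[Va]{Va} S. Varma, \emph{On a result of M\oe glin and Waldspurger in residual characteristic 2}, Math. Z. 277 (2014).
\bibitem[Wa03]{Wa03} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques, d'apr\`es Harish-Chandra}, J. Inst. Math. Jussieu 2 (2003).
\bibitem[Wa10a]{Wa10} J.-L. Waldspurger, \emph{Une formule int\'egrale reli\'ee \`a la conjecture locale de Gross--Prasad}, Compos. Math. 146 (2010).
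\bibitem[Wa10b]{WaF} J.-L. Waldspurger, \emph{Les facteurs de transfert pour les groupes classiques: un formulaire}, Manuscripta Math. 133 (2010).
\end{thebibliography}
\end{document}
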